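# Long-time resolution for the derivative and focusing nonlinear Schrödinger equations on arbitrary periodic backgrounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the derivative and the focusing nonlinear Schrödinger equations with smooth initial data that are periodic, up to a phase, on each of two half-lines. The two backgrounds are arbitrary. They may have different periods, infinite genus and any number of unstable modes, and no smallness or spectral condition is imposed. We prove that the solution and all its derivatives stay bounded in every cone $|x|\le v_0t$. Along every direction $x/t\to v$, all local limits of the solution have one and the same hyperelliptic spectral curve, apart from finitely many singular points that carry solitons. This curve depends only on $v$ and on the Floquet spectra of the backgrounds. The proof uses a foliation built from the Weierstrass function and needs no local parametrix.

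## 1. Introduction

This paper concerns the long-time behavior of the derivative nonlinear Schrödinger (DNLS) equation
$$iu_t+u_{xx}+2i(|u|^2u)_x=0 \tag{1}$$
and of the focusing nonlinear Schrödinger (NLS) equation
$$iu_t+u_{xx}+2|u|^2u=0. \tag{2}$$
Both are integrable [1, 2]. Let $p_\pm$ be smooth functions with $p_\pm(x+\ell_\pm)=e^{i\alpha_\pm}p_\pm(x)$, where $\ell_\pm>0$ and $\alpha_\pm\in\mathbb R$. We take smooth initial data with
$$u_0=p_-\ \text{ for }x\le0,\qquad u_0=p_+\ \text{ for }x\ge x_*,\qquad u_0\not\equiv p_-. \tag{3}$$
Up to translation, this covers every nonzero compactly supported perturbation of an elliptic wave, or of any other smooth periodic wave.

Ling and Tang [3] constructed the $N$-elliptic localized solutions of (1) and showed that they split into single localized waves over shifted copies of the background. They view this as evidence for a generalized soliton resolution conjecture; see also [4]. For general data, resolution on the zero background was proved in [5, 6] by the method of Deift and Zhou [7]. Finite-gap backgrounds have been treated for several equations with a self-adjoint Lax operator [8, 9, 10].

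Periodic waves of (1) and (2) are often modulationally unstable [11], and then the background need not survive. For the constant background of (2), Biondini and Mantzavinos [12] found a wedge of modulated elliptic waves whose parameters do not depend on the perturbation. Plane-wave backgrounds, including steps, were studied in [13, 14] for (2) and in [15, 16] for equations of derivative type. These works use a $g$-function [17] built separately for each sector. Ma and Fan [18] treat finite-genus backgrounds of (2) in particular regions and without solitons. Grava, Jenkins, Zhang and Zhang [19] develop inverse scattering on an elliptic background, motivated by the open question of what unstable perturbations do over long times. We know of no result on the long-time behavior over an unstable background of infinite genus, although a generic periodic wave has infinite genus.

Our first result, Theorem 1, is that the instability saturates: all derivatives of $u$ are bounded in every cone $|x|\le v_0t$.

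Our main result, Theorem 2, identifies the local limits. For every $v\in\mathbb R$ there is a curve $y^2=R_v(z)$, determined by $v$ and the two Floquet spectra. If $t_n\to\infty$ and $x_n/t_n\to v$, then every limit of $u(x+x_n,t+t_n)$ has spectral curve $y^2=R_v(z)S(z)^2$ with $S$ a polynomial. This is the structure of the solutions of [3], with the elliptic curve replaced by a universal one. No ray is excluded, and eigenvalues, resonances and spectral singularities of any multiplicity are allowed. The theorem determines the spectral curve of the limits, but not their phases or a rate of convergence.

The proof rests on the four Floquet solutions, which give four points of the Riemann sphere moving with the spectral parameter. We extend their motion to the whole sphere by means of the function $\wp$. The velocity of this motion, transported to $(x,t)$, satisfies a Cauchy–Riemann inequality whose coefficient is independent of $(x,t)$. After division by $t$ it converges to a Lax matrix of the limit.

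Several ingredients come from other subjects. The motion is the Betti foliation of an elliptic surface, whose tangencies are counted in [20, 21]. Yamanoi [22] used holomorphic motions for moving targets in value distribution theory. We describe $R_v$ by a harmonic map into a tree [23, 24], which plays the role of the extremal contours of [25, 26]. The form of Theorem 2 is modeled on Remling's theorem on right limits [27].

Section 2 collects the spectral theory, and Section 3 proves two estimates in a cone. Section 4 defines the universal curve. Section 5 proves the main theorems, and Section 6 computes the curve in two cases. The foliation is constructed in Appendix A.

## 2. The Lax pair and its Weyl and Floquet solutions

In this section we put both equations in one form and describe the Lax pair for large values of the spectral parameter $z$. We write $^*$ for complex conjugation, $^\dagger$ for Hermitian conjugation, and a prime for $\partial_z$.

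### 2.1. The Weyl solutions and global existence

The Lax pair is $T_x=UT$, $T_t=VT$. For (1),
$$U=\begin{pmatrix}-iz&2iu\\ izu^*&iz\end{pmatrix},\quad V=2(z-|u|^2)U+\begin{pmatrix}0&-2u_x\\ zu_x^*&0\end{pmatrix},\quad G=\begin{pmatrix}z&0\\0&2\end{pmatrix}.$$
This is the pair of [3], conjugated by $\mathrm{diag}(1,\lambda)$, with $z=2\lambda^2$. For (2),
$$U=\begin{pmatrix}-iz&u\\ -u^*&iz\end{pmatrix},\quad V=2zU+i\begin{pmatrix}|u|^2&u_x\\ u_x^*&-|u|^2\end{pmatrix},\quad G=I.$$
Let $T(x,t;z)$ be the solution with $T(0,0;z)=I$, and put $\theta=zx+2z^2t$. The matrix $T$ is entire, $\det T=1$, and
$$T^\dagger GT=G\quad(z\in\mathbb R),\qquad\text{so that}\qquad\|T\|\le2+z\quad(z\ge\tfrac12). \tag{4}$$

Write $U=zU_1+U_0$. The eigenvalues of $U_1$ are $\mp i$. The usual recursion gives a formal series $\hat\Psi=(\hat\psi_1,\hat\psi_2)$ in $1/z$ with unit diagonal, whose coefficients are differential polynomials in $u,u^*$. It gauges $U$ and $V$ to diagonal matrices $-iz\sigma_3+O(1)$ and $-2iz^2\sigma_3+O(1)$. In estimates, $N$ is an arbitrary integer and $\hat\Psi$ is truncated at a sufficiently high order.

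Put $\hat\Pi=\hat\Psi\sigma_3\hat\Psi^{-1}=\sum_j\Pi_jz^{-j}$. Then $u^*$ is a constant multiple of an entry of $\Pi_0$ for (1), and of $\Pi_1$ for (2). Also $\partial_x\Pi_j=[U_1,\Pi_{j+1}]+[U_0,\Pi_j]$. Hence
$$\partial_x^mu\ \text{ is bounded in terms of }\ \Pi_0,\dots,\Pi_{m+1}. \tag{5}$$

**Lemma 1.** *Let $u$ be a solution with bounded derivatives on $\mathbb R\times[0,t_1]$. Let $\rho$ be large and*
$$\mathcal U=\{|z|\ge\rho,\ |\operatorname{Im}z|\ge1/|z|\}.$$
*For $z\in\mathcal U$ the $x$-equation has an exponential dichotomy. There is a holomorphic matrix*
$$\Psi(z)=(\psi_1,\psi_2)=\hat\Psi(0,0;z)+O(|z|^{-N})$$
*with unit diagonal such that, for $\operatorname{Im}z>0$, $T\psi_1$ decays at $-\infty$ and $T\psi_2$ decays at $+\infty$. For $\operatorname{Im}z<0$ the roles are exchanged. Here $\rho$ and the constants depend only on bounds for the derivatives of $u_0$.*

*For fixed $(x,t)$, the matrix $T\Psi e^{i\theta\sigma_3}$ is bounded on $\mathcal U$, the matrix $T$ is bounded off $\mathcal U$, and $\Pi=T\Psi\sigma_3\Psi^{-1}T^{-1}$ has the asymptotic expansion $\hat\Pi(x,t;z)$.*

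*Proof.* In the gauge $\hat\Psi$, the $x$-equation has the coefficient $\mathrm{diag}(d_1,d_2)+O(|z|^{-N})$. For real $z$, (4) gives
$$2\operatorname{Re}d_j=-\partial_x\log|\hat\psi_j^\dagger G\hat\psi_j/G_{jj}|+O(|z|^{1-N}),$$
and the logarithm is $O(1/z)$. Compare $z$ with the nearest real point of the same modulus. We find that $\operatorname{Re}d_{1,2}=\pm\operatorname{Im}z\,(1+O(|z|^{-2}))$, up to the $x$-derivative of a bounded function and an error $O(|z|^{1-N})$.

The diagonal system therefore has a dichotomy with rate at least $1/(2|z|)$. By contraction, so does the full system, and its stable and unstable lines are within $O(|z|^{1-N})$ of the axes.

This applies at each time for large $|z|$. The lines are transported by $T$, since $V$ is bounded in $x$. Integrating the gauged system from $(0,0)$ to $(x,t)$ gives the last assertions; off $\mathcal U$ we use that $\operatorname{Im}\theta$ is bounded. ∎

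**Lemma 2.** *Let $X$ be a bounded, locally Lipschitz matrix function on $|z|\ge Y$, with $\|\bar\partial X\|\le C_0|z|^{-3}\|X\|_\infty$. If $Y$ is large in terms of $C_0$, then for every $c>0$*
$$\|X\|_\infty\le C(Y,c)\sup_{Y\le|z|\le Y+c}\|X\|.$$
*If also $\|\bar\partial X\|\le C_N|z|^{-N}\|X\|_\infty$, then $X$ has an expansion in $1/z$ up to order $N-3$, with coefficients $O(\|X\|_\infty)$.*

*Proof.* Let $\eta$ be a cutoff that rises from $0$ to $1$ across the annulus. By Liouville's theorem, $\eta X$ is a constant plus the Cauchy transform of $X\bar\partial\eta+\eta\bar\partial X$. The constant is found by setting $z=0$. The second term contributes at most $\frac12\|X\|_\infty$ for large $Y$, and can be absorbed. The remaining coefficients of the expansion are moments of $\bar\partial(\eta X)$. ∎

Let $p_\pm(x,t)$ be the solutions with initial values $p_\pm$. For global existence of periodic solutions of (1), see [28]. The following argument covers them too.

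**Proposition 1.** *For the data (3) there is a unique global smooth solution with $u-p_\pm\in H^\infty$ near $\pm\infty$. Its derivatives are bounded on every strip $\mathbb R\times[0,t_1]$, and it depends continuously on the data.*

*Proof.* The energy method [29] applies first to $p_\pm$, and then to the difference $w$ between $u$ and a smooth interpolation of $p_\pm(x,t)$. Indeed, the first-order terms $|u|^2w_x$ and $u^2w_x^*$ form a symmetric real system. The method gives local well-posedness, and continuation as long as $\|u\|_\infty+\|u_x\|_\infty$ is bounded. By translation, it suffices to bound $u$ and $u_x$ at $(0,t)$, for $t\le t_1$, in terms of $t_1$ and bounds for the derivatives of $u_0$.

Let $\tilde\Psi$ interpolate between $\Psi$ for $|\operatorname{Im}z|\ge2/|z|$ and $\hat\Psi(0,0;z)$ for $|\operatorname{Im}z|\le1/|z|$. In the transition region $|\operatorname{Im}\theta|\le8t_1$. Hence Lemma 2 applies to $X=T\tilde\Psi e^{i\theta\sigma_3}$.

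With $\mathcal M(r)=\max_{|z|\le r}\|T\|$, it gives $\mathcal M(2Y)\le C\|X\|_\infty\le C\mathcal M(Y+1)$. By (4) and the two-constants theorem, $\mathcal M(Y+1)\le C\mathcal M(2Y)^q$ with $q<1$. So $X$ and its first coefficients are bounded. Since $\Pi=X\sigma_3X^{-1}$ on the imaginary axis, (5) finishes the proof. ∎

### 2.2. The Floquet solutions

With $x_+=x_*$ and $x_-=-\ell_-$, define the entire matrices
$$M_\pm=T(x_\pm,0)^{-1}e^{-i\alpha_\pm\sigma_3/2}\,T(x_\pm+\ell_\pm,0),\qquad K_\pm=\tfrac12(M_\pm-M_\pm^{-1}).$$
Then $K_\pm^2=R_\pm I$, where $R_\pm=(\frac12\operatorname{tr}M_\pm)^2-1$ depends only on $p_\pm$. Let $\Gamma_\pm$ be the normalization of the curve $y^2=R_\pm(z)$. Each of its points carries a multiplier $\mu=\frac12\operatorname{tr}M_\pm+y$ and an eigenline of $K_\pm$.

For large $|\operatorname{Im}z|$, the solution decaying at $+\infty$ corresponds to the point of $\Gamma_+$ with $|\mu|<1$. The solution decaying at $-\infty$ corresponds to the point of $\Gamma_-$ with $|\mu|>1$. We call these the *Weyl points*.

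**Lemma 3.** *The large zeros of $R_\pm$ form pairs with real midpoints $z_k^\pm=(\pi k-c_\pm)/\ell_\pm+O(1/k)$ and separations $\gamma_k^\pm=O(|k|^{-N})$. The constants $c_\pm$ depend continuously on $p_\pm$.*

*For large $z$ with $|z-z_k^\pm|\ge|z_k^\pm|^{-3}$ for all $k$, the matrix $K_\pm$ has a holomorphic matrix of eigenvectors $\Psi^\pm=\hat\Psi(0,0;z)+O(|z|^{-N})$ with unit diagonal. For $\Psi^+$ we also require $|\operatorname{Im}z|\le3$.*

*Proof.* Integrating the gauged system over one period gives
$$M_\pm=\hat\Psi\big(e^{-i\varphi_\pm\sigma_3}+O(|z|^{-N}e^{\ell_\pm|\operatorname{Im}z|})\big)\hat\Psi^{-1},\qquad\varphi_\pm=\ell_\pm z+c_\pm+O(1/z). \tag{6}$$
For $M_+$ we have also conjugated by $T(x_*,0)$, which is why we restrict to a strip. In a strip, $R_\pm=-\sin^2\varphi_\pm+O(|z|^{-N})$, and $R_\pm$ is real on $\mathbb R$ by (4). Since $N$ is arbitrary, the claims follow from Rouché's theorem and the perturbation of simple eigenvalues. ∎

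We put $\Pi_\pm=T\Psi^\pm\sigma_3(T\Psi^\pm)^{-1}=TK_\pm T^{-1}/\sqrt{R_\pm}$. The four eigenlines of $K_+$ and $K_-$ are the roots of the quartic form $\det(\phi,K_+\phi)\det(\phi,K_-\phi)$. Its discriminant is a constant multiple of
$$\mathfrak D=R_+R_-\big(\det[K_+,K_-]\big)^2.$$

**Lemma 4.** *Under (3), $\mathfrak D\not\equiv0$.*

*Proof.* Otherwise $K_+$ and $K_-$ always share an eigenline. For $z>0$ they are skew-adjoint for the positive form $G$, so they commute, and hence they commute for all $z$. Then $u_0$ and $p_-$ have the same matrix $\Psi$.

Let $T_p$ and $U_p$ belong to $p_-$. By Lemma 1, $A(x)=T(x,0)T_p(x,0)^{-1}$ is bounded in $z$, hence independent of $z$. It satisfies $A_x=UA-AU_p$. It is diagonal: for (1) by (4), and for (2) by comparing the coefficients of $z$. Since $U_0$ is off-diagonal, $A_x=0$. Thus $A=I$ and $u_0\equiv p_-$, contrary to (3). ∎

## 3. Two estimates in a cone

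In this section we bound the growth of $T$, and we reduce the boundedness of $u$ to a bound on one annulus. Fix $v_0>0$ and the cone $\mathcal C=\{t\ge1,\ |x|\le v_0t\}$, and take $\rho\ge v_0$.

We shall deform the data. Choose a cutoff $0\le\chi\le1$ with $\chi(u_0-p_-)\not\equiv0$, supported in $[0,x_*]$ after enlarging $x_*$. Fix a small $\varepsilon>0$ and put
$$u_0^\kappa=\kappa u_0+(1-\kappa)\varepsilon\chi\,(u_0-p_-),\qquad0\le\kappa\le1. \tag{7}$$
Each $u_0^\kappa$ satisfies (3) with backgrounds $\kappa p_\pm$. All constants below are uniform in $\kappa$ and in $(x,t)\in\mathcal C$.

On $\mathcal U\cap\{\pm\operatorname{Re}z\ge\rho\}$, the matrices $\Psi$ and $\Psi^\pm$ share a column, and $\pm\operatorname{Im}\theta$ has the sign of $\operatorname{Im}z$. Consequently, wherever Lemma 3 applies in this set,
$$\Psi^\pm e^{i\theta\sigma_3}=\Psi e^{i\theta\sigma_3}B,\qquad B\text{ triangular},\quad\|B\|\le C. \tag{8}$$

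**Proposition 2.** *For $(x,t)\in\mathcal C$,*
$$\|T\|\le(2+|z|)\,e^{|\operatorname{Im}\theta|+Ct}\ \text{ on }\mathbb C,\qquad\|T\Psi e^{i\theta\sigma_3}\|\le|z|\,e^{Ct}\ \text{ on }\mathcal U.$$

*Proof.* Put $m=\log\|T\|-|\operatorname{Im}\theta|-\log(2+|z|)$ and $\mathfrak m=\max(0,\sup_zm)$, which is finite by Lemma 1. Call an upper bound *improved* if it has the form $q\mathfrak m+Ct$ with a constant $q<1$. We show that $m$ has an improved bound everywhere. This gives $\mathfrak m\le Ct$.

*Step 1.* We have $|\operatorname{Im}\theta|\le Ct$ for $|z|\le8\rho$ and for $|\operatorname{Im}z|\le4/|z|$. Use (4) and the two-constants theorem in the disc $|z|<8\rho$ slit along $[1,2]$, and in half-discs of radius $2/s$ centered at points $s\ge\rho$. This gives an improved bound for $|z|\le4\rho$ and on the right half of $\mathbb C\setminus\mathcal U$.

*Step 2.* The function $\beta=\log\|T\Psi e^{i\theta\sigma_3}/z\|$ is subharmonic and bounded above in $\mathcal U$. On $\partial\mathcal U$ it is at most $m+Ct$. The part of $\partial\mathcal U$ not covered by Step 1 lies along the negative axis, and has harmonic measure at most $4/5$ at points with $|\arg z|\le3\pi/4$. At these points $\beta$ has an improved bound, and so does $m\le\beta+C$.

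*Step 3.* Write $z_k=z_k^-$ and $\delta_k=|z_k|^{-3}$. Choose $\rho'\in[2\rho,3\rho]$ with $-\rho'$ midway between two of the $z_k$. Let $\Lambda$ be the sector $\{|z|\ge\rho',\ |\arg z-\pi|\le\pi/4\}$ without the discs $|z-z_k|<\delta_k$. With the Hilbert–Schmidt norm, put
$$f=\log\|T\Psi^-e^{i\theta\sigma_3}/z\|,\qquad w=At\sum_{z_k<-\rho'}|z_k|^{-2}\log|1-z_k/z|.$$
On $\Lambda$, the function $f$ is subharmonic and tends to $-\infty$ at infinity, by (8) and Lemma 1. The function $w$ is harmonic, and $|w|\le CAt$.

On the annulus $\delta_k\le|z-z_k|\le2\delta_k$, the function $f$ differs by at most $Ct|z_k|^{-2}$ from $\log\|T\hat\Psi(0,0;z)/z\|$, which is subharmonic in the whole disc. So the maximum of $f$ on the inner circle exceeds its maximum on the outer circle by at most $2Ct|z_k|^{-2}$. Between these circles $w$ increases by $At\big(|z_k|^{-2}\log2+O(\delta_k)\big)$.

For a large constant $A$, the maximum of $f+w$ on $\Lambda$ is therefore not attained on a small circle. It is attained on the two rays or on the arc, where $f$ has an improved bound by Steps 1–2 and (8). Hence $m\le f+C$ has an improved bound on $\Lambda$, and in the small discs by the maximum principle.

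This proves the first inequality. The second follows from $\beta\le\mathfrak m+Ct$. ∎

From now on $z_k$ runs over the large positive $z_k^+$ and the large negative $z_k^-$. Fix $c>0$ much smaller than $1$ and than their spacings, and put $B_k=\{|z-z_k|\le c\}$. Call a large radius $Y$ *good* if $\big||z_k|-Y\big|>10c$ for all $k$. By Lemma 3, every $\kappa$ has a neighborhood for which there are arbitrarily large common good radii.

We glue $\Pi$ and $\Pi_\pm$ into one matrix $X(x,t;z)$ for large $|z|$.

- For $|\operatorname{Im}z|\ge2$, put $X=\Pi$.
- For $|\operatorname{Im}z|\le1$ and $\pm\operatorname{Re}z>0$, outside the $B_k$, put $X=\Pi_\pm$.
- For $1\le|\operatorname{Im}z|\le2$, interpolate with a fixed cutoff in $\operatorname{Im}z$.
- In $B_k$, split the Laurent series of $\Pi_\pm$ on $\partial B_k$ into its regular and principal parts. Multiply the principal part by a cutoff that vanishes for $|z-z_k|\le c/2$ and equals $1$ near $\partial B_k$.

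For a good radius $Y$, set
$$\mathcal N(\kappa,x,t)=\sup_{Y\le|z|\le Y+c}\|X\|.$$
This quantity is continuous in $\kappa$.

**Proposition 3.** *If the good radius $Y$ is large enough, then $\sup_{|z|\ge Y}\|X\|\le C\mathcal N$ in $\mathcal C$. Each derivative of $u$ at $(x,t)$ is bounded in terms of $\mathcal N$.*

*Proof.* For fixed $(x,t)$, $X$ is bounded, by Lemma 1 and (8). By Lemma 2 and (5), it suffices to show that $\|\bar\partial X\|\le C_N|z|^{-N}\|X\|_\infty$, with $C_N$ independent of $Y$.

Let $1\le|\operatorname{Im}z|\le2$, and let $\psi$ be the common column of $\Psi$ and $\Psi^\pm$. The difference $\Pi-\Pi_\pm$ is a bounded multiple of the map $\phi\mapsto\det(T\psi,\phi)\,T\psi$. By Proposition 2, for large $|z|$,
$$\|\Pi-\Pi_\pm\|\le C|z|^2e^{Ct-2|\operatorname{Im}\theta|}\le e^{-t|z|}. \tag{9}$$

Next consider $B_k$. Drop the sign $\pm$, and write $K$ for $TK_\pm T^{-1}$. On $\partial B_k$ we have $|R|\asymp1$, so $\|K\|\le C\|X\|_\infty$ in $B_k$. We claim that
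$$\|K(z_k)\|\le C|z_k|\,\gamma_k\,\|X\|_\infty. \tag{10}$$
If $G(z_k)$ is positive, this holds because $K(z_k)$ is skew-adjoint for $G$, with eigenvalues $O(\gamma_k)$.

Otherwise, consider the Hermitian matrix $A(z)=iGK$ for real $z$. At the points $z_k\pm\delta$ with $\gamma_k<\delta\le c$, we have $\det A=R\det G>0$, so $A$ is definite. Its sign is independent of $\delta$ and of $(x,t)$. By (6), $A=\sin\varphi\;G\hat\Pi+o(1)$ at $(x,t)=(0,0)$ and $\delta=c$, so the signs at $z_k\pm\delta$ are opposite. Therefore
$$\|A(z_k+\delta)\|\le\|A(z_k+\delta)-A(z_k-\delta)\|.$$
Cauchy's estimate and the limit $\delta\downarrow\gamma_k$ give (10).

Finally, for $c/4\le|z-z_k|\le c$ we have $R^{-1/2}=e(z)/(z-z_k)+O(\gamma_k^2)$, where $e$ is holomorphic and bounded in $B_k$. By (10), the principal part of $K/\sqrt R$ is $O(|z_k|\gamma_k\|X\|_\infty)$ where the cutoff is nonzero. Since $\gamma_k=O(|k|^{-N})$, the proof is complete. ∎

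## 4. The universal spectral curve

In this section we define the curve using only $\Gamma_\pm$ and $v$. Put $\theta_v=vz+2z^2$. A function on the disjoint union $\Gamma_+\sqcup\Gamma_-$ has four branches over a generic point $z$.

**Definition 1.** Let $b$ be a real function on $\Gamma_+\sqcup\Gamma_-$, defined over the complement of a discrete subset of $\mathbb C$ and bounded over bounded sets. Let $H(z)$ be the largest of its branches. We call $b$ *admissible for $v$* if the following hold.

- **(A1)** Locally, the four branches are $h,\,-h,\,|h|,\,|h|$ in some order, with $h$ harmonic and nonconstant.
- **(A2)** $H\le|\operatorname{Im}\theta_v|+C$ everywhere, and $H=0$ on $[1,2]$.
- **(A3)** For large $|\operatorname{Im}z|$, the bound $b\le-|\operatorname{Im}\theta_v|+C$ holds at the Weyl point of $\Gamma_+$ if $\operatorname{Re}z\ge-v/4$, and at the Weyl point of $\Gamma_-$ if $\operatorname{Re}z\le-v/4$.

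We put $Q=-4(\partial_zh)^2$, which is single-valued. On each component of $\{H>0\}$, exactly one branch is negative, and it equals $-H$.

**Proposition 4.** *For each $v$ there is at most one admissible function. It extends continuously, and $Q$ is meromorphic with at most simple poles. Each pole $p$ is a branch point of $\Gamma_+$ or $\Gamma_-$ such that the two branches of $b$ on that curve have zero sum near $p$.*

*Proof.* The function $H\ge0$ is subharmonic and locally bounded, so it has locally finite Dirichlet integral. As $|Q|=|\nabla H|^2$, the singularities of $Q$ are at most simple poles. The resulting bound $|\nabla b|\le C|z-p|^{-1/2}$ gives continuity.

Let $p$ be a pole. If $H(p)>0$, then $H$ would be harmonic near $p$, which is impossible. So $H=|\operatorname{Im}\int_p^z\sqrt Q|$, and near $p$ the set $\{H>0\}$ is a slit disc. By (A1), the negative branches on the two sides of the slit are different. The negative branch is therefore not single-valued around $p$, which proves the assertion on poles.

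For uniqueness, consider the vectors in $\mathbb R^4$ with one entry $-H$ and three entries $H$, where $H\ge0$. In the maximum norm they form a tree with four legs. By (A1), an admissible function is locally a geodesic of this tree composed with a harmonic function. The distance between two geodesics of a tree is jointly convex. So for two admissible functions, $d(z)=\max|b-\tilde b|$, taken over the four branches, is subharmonic on $\mathbb C$.

By (A2) and (A3), $d$ is bounded outside a horizontal strip and is $O(1+|z|)$ inside it. By the Phragmén–Lindelöf principle it is bounded, hence constant. It vanishes on $[1,2]$. ∎

Existence will be a by-product of the next section.

## 5. Asymptotic analysis of the solution

In this section we first find the limiting Lax matrix, assuming that $\mathcal N$ stays bounded. We then remove that assumption and deduce the main theorem.

### 5.1. The limiting Lax matrix

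Let $Z$ be the zero set of $\mathfrak D$, which is discrete by Lemma 4. The next lemma is proved in Appendix A.

**Lemma 5.** *The space $(\mathbb C\setminus Z)\times\mathbb{CP}^1$ has a foliation whose leaves, over each disc in $\mathbb C\setminus Z$, are holomorphic graphs, with the following properties.*

1. *The four eigenlines of $K_\pm$ are leaves.*
2. *Locally in $z$, the leaves have holomorphic lifts $\psi(z)\in\mathbb C^2$ with $|\psi|\asymp1$. Any two distinct leaves satisfy $|(\log\det(\psi,\tilde\psi))'|\le C$.*
3. *Let $T(z)$ be entire with $\det T=1$. Define $F(z,\phi)$, homogeneous of degree two in $\phi\in\mathbb C^2$, by $F(z,T\psi)=\det\big(T\psi,(T\psi)'\big)$ for all leaves. Then*
$$|\partial_{\bar z}F|\le|F|/\operatorname{dist}(z,Z), \tag{11}$$
*and $F=O(|\mathfrak D|^{-2})$ near $Z$. Moreover, $F(z,\cdot)$ differs from a quadratic form by at most $C|\phi|^2$, with $C$ independent of $T$.*

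*The constants $C$ are locally uniform in $(z,\kappa)$ away from $Z$.*

We shall use item 2 as follows. Suppose that on a disc two leaves satisfy
$$T(\psi_{(1)},\psi_{(2)})=E\,\mathrm{diag}(\nu_1,\nu_2),$$
where $E$ is holomorphic and bounded and $\det E=1$. Then $(\log\nu_1\nu_2)'=O(1)$. Any other leaf is $\psi=a_1\psi_{(1)}+a_2\psi_{(2)}$, with $a_j'/a_j=O(1)$ by Cramer's rule. Hence, on a smaller disc,
$$T\psi=E\binom{a_1\nu_1}{a_2\nu_2},\qquad F(z,E\phi)=-2\,\frac{\nu_1'}{\nu_1}\,\phi_1\phi_2+O(|\phi|^2). \tag{12}$$

**Proposition 5.** *Let $(x_n,t_n)\in\mathcal C$, with $t_n\to\infty$, $x_n/t_n\to v$ and $\kappa_n\to\kappa$, and let $\mathcal N(\kappa_n,x_n,t_n)$ be bounded. Write $T_n$ for the corresponding matrices. Along a subsequence, there are an admissible function $b$ and a traceless matrix $L(z)$, with $\mathfrak D^6L$ entire and $\det L=Q$. Locally uniformly outside a discrete set, the following hold.*

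- **(a)** *$t_n^{-1}\log|T_n\psi_{(j)}|\to b_j$ for lifts $\psi_{(j)}$ of the four eigenlines, where $b_j$ are the branches of $b$.*
- **(b)** *If $b_i+b_k=0$ on an open set, then the involution with eigenlines $T_n\psi_{(i)}$ and $T_n\psi_{(k)}$ converges there to $\pm iL/\sqrt Q$.*
- **(c)** *$\|L\|\le C$ on $[1,2]$, with $C$ independent of the sequence.*

*Proof.* Let $F_n$ correspond to $T_n$. We pass to subsequences without comment.

*Step 1: compactness.* Take a point with $|z|>Y$ outside $Z$ and the discs $B_k$. By Proposition 3 and (9), one of $\Pi,\Pi_\pm$ is bounded near it, and so converges. Its eigenvectors give a convergent frame $E_n$ as in (12). The function $\nu_1$ has no zeros, and $\big|\log|\nu_1|\big|\le Ct_n$ by Proposition 2. So $\nu_1'/\nu_1=O(t_n)$. Thus $F_n=O(t_n)$ on arbitrarily large circles.

Fix $\phi$ and the disc bounded by such a circle. By (11), $\partial_{\bar z}F_n=a_nF_n$ with $|a_n|\le C+\sum_p|z-p|^{-1}$. The sum is over the zeros of $\mathfrak D_n$ in a slightly larger disc, and their number is bounded. The Cauchy transform $\omega_n$ of $a_n$ over our disc satisfies
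$$|\omega_n|\le C+2\sum_p\log^+\frac1{|z-p|},\qquad\text{so that}\qquad e^{|\omega_n|}\le C|\mathfrak D_n|^{-2}.$$
The function $\mathfrak D_n^4e^{-\omega_n}F_n$ is holomorphic, with removable singularities. The maximum principle gives
$$|F_n|\le Ct_n|\mathfrak D_n|^{-6}.$$
By (11), the functions $F_n/t_n$ are equicontinuous in $z$ away from $Z$. By the last assertion of Lemma 5, item 3,
$$F_n(z,\phi)/t_n\to\det(\phi,L(z)\phi) \tag{13}$$
locally uniformly, where $L$ is traceless and continuous on $\mathbb C\setminus Z$.

By (4), Proposition 2 and the two-constants theorem, $\|T_n\|\le Ce^{Ct_n|\operatorname{Im}z|}$ near $[1,2]$. So $\|T_n'\|\le Ct_n$ on $[1,2]$. At its points outside $Z$ we have $F_n=\det(\phi,T_n'T_n^{-1}\phi)+O(1)$, which proves (c).

Next, $\det L\not\equiv0$. Otherwise (12) would show that $t_n^{-1}\log|T_n\psi_1|$ tends to a constant on $\{\operatorname{Im}z>2,\ |z|>Y\}\setminus Z$, where $\psi_1$ is the first column of $\Psi$. But its limit is $\operatorname{Im}\theta_v+O(1)$, by Proposition 2 and $\det T_n=1$.

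*Step 2: $L$ is holomorphic.* Let $\det L(z_0)\ne0$. Near $z_0$, the matrix $L$ has continuous eigenvalues $\pm k(z)$ and eigenlines $e_\pm(z)$. By (13), along a segment each transported leaf $[T_n\psi]$ solves a differential equation on $\mathbb{CP}^1$. Its vector field, divided by $t_n$, converges uniformly to the field induced by $L\,dz$. If $\operatorname{Re}(k\,dz)>0$, then $e_+$ is a uniformly attracting zero of that field. A solution starting at $e_+$ then stays within $o(1)$ of $e_+$ along the segment.

Choose $z_1$ near $z_0$ with $k(z_0)(z_0-z_1)>0$, and take the transported leaf through $e_+(z_1)$. Using the segments that start at $z_1$, we see that it converges to $e_+$ uniformly near $z_0$. In the same way another leaf converges to $e_-$. So $e_\pm$ are holomorphic.

These two leaves give a convergent frame $E_n$. By (12) and (13), $\nu_1'/(t_n\nu_1)\to k$. Hence $k$ and $L$ are holomorphic near $z_0$.

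By Radó's theorem, $\det L$ is holomorphic on $\mathbb C\setminus Z$. Its zeros are isolated, so $L$ is holomorphic there too. By Step 1, $\mathfrak D^6L$ is entire.

*Step 3: the function $b$.* Work outside $Z$ and the zeros of $\det L$, and put $h=\operatorname{Re}\int k\,dz$ locally. By (12) and Proposition 2, the limits in (a) exist, are bounded over bounded sets, and have the form
$$b_j=\max(h+s_j,\,-h+\tilde s_j),\qquad s_j,\tilde s_j\in[-\infty,\infty). \tag{14}$$
Any two of the eigenlines span $\mathbb C^2$, and $\det T_n=1$. So for $i\ne k$,
$$\max(b_i,b_k)=H,\qquad b_i+b_k\ge0.$$
At each point, at most one branch is smaller than $H$. By (14), each point therefore has a neighborhood on which all branches but two, say $b_i$ and $b_k$, equal $H$. There
$$g:=\max_jb_j+\min_jb_j=b_i+b_k.$$
Thus $g\ge0$ is subharmonic, and it extends subharmonically to $\mathbb C$. On the large circles of Step 1 we have $g=0$, because $|T_n\psi_{(1)}||T_n\psi_{(2)}|$ is bounded there. Hence $g\equiv0$.

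Suppose that $b_i+b_k=0$ on a disc. Both are convex functions of $h$, so both are affine. After exchanging $i$ and $k$ if necessary,
$$b_i=h+s_i>-h+\tilde s_i,\qquad b_k=-h+\tilde s_k>h+s_k.$$
Together with $g\equiv0$, this gives (A1) and $Q=-k^2=\det L$. By (12), it also shows that the lines $T_n\psi_{(i)}$ and $T_n\psi_{(k)}$ converge to $e_+$ and $e_-$, which is (b). Conditions (A2) and (A3) follow from Proposition 2 and (4). ∎

### 5.2. Uniform bounds

**Lemma 6.** *If the good radius $Y$ is large enough, there is a constant $\mathcal N_0$ such that every sequence as in Proposition 5 satisfies $\limsup\mathcal N(\kappa_n,x_n,t_n)\le\mathcal N_0$.*

*Proof.* We may assume that $\mathcal N$ converges to a limit $\mathcal N_\infty$. No constant below depends on $\mathcal N_\infty$.

Let $\mathcal A=\{Y-c\le|z|\le Y+2c\}$. Near a point of $\mathcal A$, let $b_i,b_k$ be the branches given by the eigenlines of $\Pi$ or $\Pi_\pm$, whichever enters $X$. Proposition 2 and (8) give
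$$b_i\le\operatorname{Im}\theta_v+C_1,\qquad b_k\le-\operatorname{Im}\theta_v+C_1,\qquad\big|H-|\operatorname{Im}\theta_v|\big|\le C_1, \tag{15}$$
with $C_1$ independent of $Y$. We claim that for large $Y$,
$$b_i+b_k=0\quad\text{and}\quad|Q|\asymp Y^2\qquad\text{near }\mathcal A. \tag{16}$$

Where $|\operatorname{Im}\theta_v|>C_1$, one of $b_i,b_k$ is negative, so their sum vanishes and $H$ is harmonic. If this holds on a disc of radius $c$, then (16) at its center follows from (15).

It remains to treat discs $B(z_0,2c)$ with $|\operatorname{Im}\theta_v(z_0)|\le C_1$ and $\operatorname{dist}(z_0,\mathcal A)\le c$. The disc $B(z_0,4c)$ contains no branch point, so $Q$ is holomorphic there by Proposition 4. Take any sequence of such discs with $Y\to\infty$, and translate their centers to $0$. By (15), a subsequence of $H/|\theta_v'(z_0)|$ converges uniformly to $|l|$, where $l$ is linear with unit gradient.

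By the Caccioppoli inequality, $Q/|\theta_v'(z_0)|^2$ is locally bounded in $L^1$, so it has a holomorphic limit. This limit is not zero, since $|l|$ is not constant. Away from its zeros, the normalized functions $h$ converge in $C^1$ to $\pm l$. So the limit is a constant of modulus one.

For large $Y$, it follows that $|Q|\asymp Y^2$ on $B(z_0,2c)$, and that $\{H=0\}$ cuts this disc into two components. Each contains points with $|\operatorname{Im}\theta_v|>C_1$, so its negative branch is $b_i$ or $b_k$. This proves (16).

By (16) and Proposition 5(b), the involutions entering $X$ converge to $\pm iL/\sqrt Q$ near $\mathcal A$. The exceptional points are covered by the maximum principle. Hence $L$ has no poles in $\mathcal A$, and Proposition 3 gives
$$\mathcal N_\infty\le C\max_{Y\le|z|\le Y+c}\|L\|,\qquad\max_{|z|=Y+2c}\|L\|\le C\mathcal N_\infty.$$
Since $\mathfrak D^6L$ is entire, a monic polynomial $D$ of bounded degree, with zeros in $|z|<Y-c$, removes the poles of $L$ in that disc. Apply the two-constants theorem to $DL$, using Proposition 5(c). We obtain $\mathcal N_\infty\le C\mathcal N_\infty^{\,q}$ with $q<1$. ∎

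**Theorem 1 (Saturation of the instability).** *Let $u$ solve (1) or (2) with the data (3). For all $v_0>0$ and $m\ge0$,*
$$\sup_{t\ge0,\ |x|\le v_0t}|\partial_x^mu(x,t)|<\infty.$$

*Proof.* Let $J$ be the set of $\kappa\in[0,1]$ for which $X$ is bounded on $\mathcal C\times\{|z|\ge Y\}$ for some $Y$. By Propositions 1 and 3, it suffices to show that $1\in J$.

First, $0\in J$. For $\kappa=0$ the datum is small and compactly supported. The Wronskian of its Jost solutions is close to $1$ in the closed half-planes, and its reflection coefficients are small in $L^2\cap L^\infty(\mathbb R)$. Normalize the columns of $T\Psi e^{i\theta\sigma_3}$ as Jost solutions with determinant one, and call the result $W$. Then $W$ is bounded and holomorphic off $\mathbb R$. It satisfies $W_+=W_-(I+\Delta)$, with $\Delta$ small in $L^2\cap L^\infty$ uniformly in $(x,t)$.

Thus $W$ is a constant $W_\infty$ plus the Cauchy transform of $W_-\Delta$, and $\|W_\pm-W_\infty\|_{L^2}\le\frac12\|W_\infty\|$. By (4), $W_\pm$ are uniformly bounded on $[1,2]$, so $W_\infty$ is uniformly bounded. By (8), the holomorphic matrices $\Pi$ and $\Pi_\pm$ are then uniformly bounded in $L^1$ near the annulus defining $\mathcal N$. So $\mathcal N$ is bounded, and $0\in J$.

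Now let $I\subset[0,1]$ be a closed interval with arbitrarily large common good radii, and let $\kappa_1\in I\cap J$. Choose such a radius $Y$ large enough that Lemma 6 applies and that $\mathcal N(\kappa_1,\cdot)$ is bounded on $\mathcal C$. Take $\mathcal N_1$ larger than this bound and than $\mathcal N_0$. By Lemma 6, there is $t_0$ such that $\mathcal N\ne\mathcal N_1$ for all $\kappa\in I$ and $t\ge t_0$. By continuity in $\kappa$, $\mathcal N<\mathcal N_1$ there. So $I\subset J$. Finitely many overlapping intervals of this kind cover $[0,1]$. ∎

### 5.3. The limiting solutions

**Definition 2.** A solution with bounded derivatives on strips is *of entire type* if there is a traceless matrix $K(x,t;z)$, entire in $z$, such that
$$K_x=[U,K],\qquad K_t=[V,K],\qquad K^2=R(z)I\not\equiv0,$$
and $K$ is bounded in $x$, locally uniformly in $(t,z)$.

By the dichotomy in Lemma 1, such a $K$ is a multiple of $\Pi$ on $\mathcal U$. It is therefore unique up to a scalar function of $z$. We normalize $K$ to have no zeros, and call $y^2=R(z)$ the *spectral curve*. It is defined up to a zero-free factor.

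Periodic solutions are of entire type, with $K$ obtained from the monodromy matrix. The solutions with polynomial $K$ are the algebro-geometric ones. Each Darboux step in [3] multiplies $R$ by a factor $(z-z_j)^2(z-z_j^*)^2$, so localized waves appear as multiple zeros of $R$.

Let $K_\pm^0$ be $K_\pm$ with its zeros divided out, and write $(K_\pm^0)^2=R_\pm^0I$. Let $R^0$ be the least common multiple of $R_+^0$ and $R_-^0$. By (10), $K_\pm$ vanishes at each large double zero of $R_\pm$ in $\pm\operatorname{Re}z>0$. So the large zeros of $R_\pm^0$ there are simple.

**Theorem 2 (Universal resolution).** *For all $p_\pm$ and every $v\in\mathbb R$ there is exactly one admissible function. Let $H_v$ and $Q_v$ belong to it. Let $R_v$ be an entire function with simple zeros exactly at the zeros and poles of $Q_v$ of odd order.*

*Let $u$ solve (1) or (2) with the data (3), and let $t_n\to\infty$ and $x_n/t_n\to v$. Then the sequence $u(x+x_n,t+t_n)$ is precompact in $C^\infty_{\rm loc}(\mathbb R^2)$. Every limit $u_\infty$ is a bounded solution of entire type, with spectral curve*
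$$y^2=R_v(z)\,S(z)^2,$$
*where $S$ is a polynomial whose degree is bounded in terms of $u_0$ and $v$. Moreover:*

1. *Outside a disc, the zeros of $R_v$ are the branch points of $\Gamma_+$ in the right half-plane and those of $\Gamma_-$ in the left half-plane.*
2. *Every zero $p$ of $S$ satisfies $H_v(p)=0$, and is a zero of $\det[K_+^0,K_-^0]$ or a multiple zero of $(R^0)^2Q_v$.*
3. *If $R_\pm^0$ have finitely many zeros, as for elliptic backgrounds, then $u_\infty$ is algebro-geometric.*

*Proof.* Take $v_0>|v|$ and $\kappa=1$. Theorem 1 gives precompactness and the boundedness of $u_\infty$, and its proof shows that $\mathcal N$ is bounded. Proposition 5 then gives an admissible function, which is unique by Proposition 4, and a matrix $L$ with $\det L=Q_v$.

Choose a meromorphic scalar $f$ such that $K=fL$ is entire and has no zeros. Transport $K$ by the Lax pair of $u_\infty$. On large circles avoiding the $B_k$, the result at $(x,t)$ is a fixed scalar multiple of $\lim X(x_n+x,t_n+t;z)$, which is bounded uniformly in $(x,t)$. By the maximum principle, $u_\infty$ is of entire type, with $R=-f^2Q_v$. Hence $R=R_vS^2$ with $S$ entire, and $R$ divides $\mathfrak D^{12}Q_v$.

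For $|z|>Y$ outside the discs $B_k$, the matrix $L/\sqrt{Q_v}$ is holomorphic, so $R\ne0$. In $B_k$, the matrices $T_nK_\pm^0T_n^{-1}$ converge by the maximum principle. Their limit is proportional to $L$, and its square $R_\pm^0$ has only simple zeros. So $R$ and $R_\pm^0$ have the same zeros in $B_k$. This proves item 1, and shows that $S$ can be taken to be a polynomial of bounded degree.

Under the hypothesis of item 3, $\lim X$ is holomorphic and bounded near infinity. Normalize $R$ to be a polynomial. Then $K$ has polynomial growth, so it is a polynomial.

To prove item 2, suppose first that $H_v(p)>0$. The negative branch is single-valued near $p$, and its eigenline has a holomorphic lift $\psi$. Choose a constant vector $\phi$ independent of $\psi(p)$. On a small circle around $p$, the vector $T_n\psi$ is exponentially smaller than the other transported eigenvectors, so $T_n\phi$ has the same limiting direction as they do. By Proposition 5(b), the involution with eigenlines $T_n\psi$ and $T_n\phi$ converges on the circle to $\pm iL/\sqrt{Q_v}$. It is holomorphic inside, so $R(p)\ne0$.

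Suppose next that $p$ is neither a zero of $\det[K_+^0,K_-^0]$ nor a multiple zero of $(R^0)^2Q_v$. There are two cases.

If $R^0(p)\ne0$, the four eigenlines are distinct at $p$. Since the data are now fixed, Lemma 5 and Proposition 5 apply with $K_\pm^0$ in place of $K_\pm$, with the same foliation. So $L$ is holomorphic at $p$, and $\det L$ has at most a simple zero there.

If $R^0(p)=0$, this zero is simple and $Q_v$ has a pole at $p$. By Propositions 4 and 5(b), one of the sequences $T_nK_\pm^0T_n^{-1}$ converges on a small circle around $p$, and hence inside it. Its limit is a multiple of $L$ whose square has a simple zero.

In both cases $R$ has at most a simple zero at $p$, so $S(p)\ne0$. ∎

**Remark.** The zeros of $\det[K_+^0,K_-^0]$ are the eigenvalues, the resonances and the zeros of the reflection coefficients of $u_0$. The equation $H_v(p)=0$ gives the only velocities at which such a point can produce a localized wave. Multiple zeros of $Q_v$ include the points where branch points merge at the boundary between two sectors.

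## 6. Persistence and destruction of the background

In this section we use uniqueness to compute the curve in two opposite situations.

### 6.1. Real branch points

**Corollary 1.** *Suppose that $\Gamma_+$ and $\Gamma_-$ have the same branch points, finite or infinite in number, and that all of them are real. Then for every $v$, the zeros of $R_v$ are exactly these points.*

*Proof.* Let $\mathcal E$ be the closure of $\{z\in\mathbb R:R_+<0\}$. It contains $[0,\infty)$ by (4). With the Green function $g$ of $\mathbb C\setminus\mathcal E$, put
$$h(z)=(v+4\operatorname{Re}z)\,|\operatorname{Im}z|+\frac1\pi\int_{\mathbb R\setminus\mathcal E}g(z,s)(v+4s)\,ds.$$
The integral is bounded, by Lemma 3 and the bound $g(z,s)\le C+\log^+(|s|/|z-s|)$. The function $h$ is harmonic off $\mathcal E$, vanishes on $\mathcal E$, and is even under conjugation.

Over $\mathbb C\setminus\mathcal E$, each curve has two sheets, one of which contains the Weyl points. Put $b=-h$ on that sheet of $\Gamma_+$, $b=h$ on that sheet of $\Gamma_-$, and $b=|h|$ on the other two sheets. By the reflection principle, (A1) holds across $\mathcal E$ outside a discrete set. Conditions (A2) and (A3) are clear.

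Finally, $h$ extends to a harmonic function on $\Gamma_+$ that is odd under the exchange of sheets. So $Q_v/R_+$ is the square of a meromorphic function. ∎

In this case the picture proposed in [3] holds locally along every ray, even in infinite genus: the limits lie on the curve of the background, with finitely many singular points.

### 6.2. Branch points on a vertical line

**Corollary 2.** *Suppose that all branch points of $\Gamma_\pm$ lie on the line $\operatorname{Re}z=a$, and let $v=-4a$. Then $Q_v=(v+4z)^2$, and every limit along $x/t\to v$ has the spectral curve $y^2=S(z)^2$.*

*Proof.* The set $\{\operatorname{Im}\theta_v\ne0\}$ consists of four quadrants without branch points. On each, put $b=-|\operatorname{Im}\theta_v|$ on the branch named in (A3), and $b=|\operatorname{Im}\theta_v|$ on the others. Adjacent quadrants have different negative branches, so $b$ is admissible. ∎

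This applies to every dnoidal wave of (2), with $a=0$. It also applies to the elliptic waves of Type 1 in [3] whose four branch points in the $z$-plane have equal real parts. Along this ray, any nonzero compactly supported perturbation, however small, removes all four branch points. What remains is the curve of a multi-soliton on the zero background.

## 7. Conclusions

For the DNLS and focusing NLS equations, data that are periodic on two half-lines produce solutions that stay bounded in every cone. Along every ray they resolve into solutions on a universal spectral curve with finitely many singular points. This gives a form of the generalized soliton resolution conjecture that holds for all smooth periodic backgrounds. Corollary 2 shows that one must allow the curve to change.

Three questions remain. We do not determine the phases of the limits or the rate of approach. Our constants depend on $v_0$, so the region $|x|/t\to\infty$ is not covered. Finally, the proof uses that $K_\pm$ are entire, so it does not apply to slowly decaying perturbations.

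## Appendix A. The Weierstrass foliation

We prove Lemma 5. On a disc in $\mathbb C\setminus Z$, the cross-ratio of the four eigenlines lifts through the modular function to a holomorphic map $\tau(z)$ into the upper half-plane. A Möbius coordinate $w$, depending holomorphically on $z$, sends the eigenlines to the four branch values of $\wp(\,\cdot\,;\tau)$ for the lattice $\mathbb Z+\tau\mathbb Z$. The leaves are the curves
$$w=\wp\big(r+s\tau(z);\tau(z)\big),\qquad r,s\in\mathbb R.$$
Another choice of ordering or of $\tau$ changes $(r,s)$ by a constant affine map. So the foliation is globally defined. The half-periods give item 1.

With $\zeta=r+s\tau$, the velocity $dw/dz$ of the leaves is
$$\xi(z,w)=\tau'\Big(\frac{\operatorname{Im}\zeta}{\operatorname{Im}\tau}\,\partial_\zeta\wp+\partial_\tau\wp\Big).$$
Near a branch value, let $\eta$ be the difference between $\zeta$ and the corresponding half-period. Then $\eta^2$ is a holomorphic coordinate on the sphere. The field $\xi$ is a holomorphic field plus a holomorphic multiple of $\eta\operatorname{Im}\eta=(\eta^2-|\eta^2|)/(2i)$. So $\xi$ is locally Lipschitz, including at $w=\infty$.

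Over a small disc, each leaf stays in a small spherical cap, and we lift it as $(1,w(z))$ in a unitary frame. Nearby leaves satisfy $|w'-\tilde w'|\le C|w-\tilde w|$ in a common chart. This gives item 2.

Differentiation and the Schwarz–Pick lemma give
$$|\partial_{\bar w}\xi|=\frac{|\tau'|}{2\operatorname{Im}\tau}\le\frac1{\operatorname{dist}(z,Z)}. \tag{17}$$
A Möbius change of coordinate that is holomorphic in $z$ preserves $|\partial_{\bar w}\xi|$. So (17) also holds for the velocity $\xi_T(z,w)=F(z,(1,w))$ of the transported leaves. These leaves are holomorphic, and therefore
$$\partial_{\bar z}\xi_T+\xi_T^*\,\partial_{\bar w}\xi_T=0$$
away from the four transported eigenlines. A constant line $[\phi]$ either meets them at isolated points, or coincides with one of them, in which case $F(\cdot,\phi)=0$. This proves (11).

Subtract from $\xi_T(z,\cdot)$ the quadratic field that agrees with it at $0,1,\infty$. By (17) and the Cauchy–Pompeiu formula, the remainder has spherical length at most $C/\operatorname{dist}(z,Z)$. This is the approximation by a quadratic form.

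Finally, let $p\in Z$. On a double cover near $p$, choose nonvanishing holomorphic lifts $\psi_{(j)}$ of the eigenlines. The product of the six squares $\det(\psi_{(i)},\psi_{(j)})^2$ divides $\mathfrak D$. So the matrix
$$P=\big(\det(\psi_{(3)},\psi_{(2)})\,\psi_{(1)},\ \det(\psi_{(1)},\psi_{(3)})\,\psi_{(2)}\big)$$
satisfies $|\det P|^2\ge|\mathfrak D|/C$. Write a leaf as $\psi=P\phi$. Either $[\phi]$ is constant, or it omits $0,1,\infty$. By Montel's theorem, its spherical derivative is $O(1/|z-p|)$. Hence
$$|\det(\psi,\psi')|\le\frac{C|\phi|^2}{|z-p|}\le\frac{C|\psi|^2}{|z-p|\,|\mathfrak D|}\le\frac{C|\psi|^2}{|\mathfrak D|^2}.$$
Since $T$ is holomorphic and invertible at $p$, this gives $F=O(|\mathfrak D|^{-2})$. ∎
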